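\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{T-duality for Lagrangian fibrations with singular fibers}
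\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective Lagrangian fibration with integral fibers has a T-dual, in any dimension and with no condition on the singularities of the fibers. The dual is a moduli space of sheaves on the fibers. It is smooth and symplectic, and is again a Lagrangian fibration with integral fibers. The Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf, which induces an equivalence of twisted derived categories and an isomorphism of integral twisted $K$-theory. In the principally polarized case this extends Arinkin's autoduality from compactified Jacobians to all such fibrations. The main step is a bound on the dimension of the dual fibers. We obtain it by using quantization in characteristic $p$ to degenerate a moduli space to a thickening of itself.
\end{abstract}

\maketitle

\section{Introduction}

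Two torus bundles $X,\hat X$ over a base $B$, carrying gerbes $\cG,\hat\cG$, are topologically T-dual when the gerbes become isomorphic on $X\times_B\hat X$ in a way that reproduces the Poincar\'e line bundle on each fiber. Baraglia \cite{bar} formulated T-duality in these terms for bundles with arbitrary monodromy, determined when an affine torus bundle has a dual, and showed that duals have isomorphic twisted $K$-theory. His stated aim was to prepare for singular fibrations. There one dualizes the smooth part, and then has to find singular fibers which complete the dual and across which the transform extends. He suggested looking to holomorphic fibrations for guidance.\\

We solve this completion problem for holomorphic Lagrangian fibrations with integral (that is, reduced and irreducible) fibers. Lagrangian fibrations are the torus fibrations relevant to mirror symmetry for hyperk\"ahler manifolds. Their singular fibers are not classified, so one cannot work with a list of local models. There is however a natural candidate for the dual. The dual of a smooth fiber parametrizes line bundles on it, and one can add all limits of these line bundles as torsion free sheaves on the singular fibers. The difficulty is that moduli spaces of sheaves on singular varieties of dimension greater than one are usually singular and of excess dimension.\\

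The problem has a long history. Mukai \cite{muk} treated smooth fibers, and Donagi and Pantev \cite{dp} studied genus one fibrations with gerbes. Bridgeland and Maciocia \cite{bm} introduced the use of the intersection theorem to prove smoothness of relative moduli spaces, and Sawon \cite{saw} constructed twisted transforms for certain symplectic fourfolds. Arinkin \cite{ari} proved that compactified Jacobians of integral curves with planar singularities are self-dual. This theorem underlies the recent results for Prym and intermediate Jacobian fibrations \cite{yu},\cite{lar} and for their twists \cite{hs}.

For an arbitrary Lagrangian fibration with integral fibers much less was known. Arinkin and Fedorov \cite{af} constructed a partial transform, involving only the non-compact group of line bundles. Sacc\`a \cite{sac} obtained compactifications from the minimal model program, but these may be singular and come with no kernel. The existence of a dual with a Poincar\'e kernel is a hypothesis in the theory of Maulik, Shen and Yin \cite{msy}, and is raised as a general question in \cite[Question 1]{bai}.\\

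Our notion of T-duality (Definition \ref{tdual}) is that of \cite{bar}, except that the isomorphism of gerbes may degenerate over the singular fibers to a twisted Cohen--Macaulay sheaf of rank one. By a {\em flat gerbe} we mean a $\mu_r$-gerbe for some $r\ge1$. The main result is as follows.

\begin{theorem}\label{main}
Let $\pi:X\to B$ be a projective Lagrangian fibration between smooth quasi-projective complex varieties, all of whose fibers are integral. Let $\cG$ be a flat gerbe on $X$ which is trivial on every fiber. Then there is a T-dual pair $(\hat X,\hat\cG)$ with the following properties.
\begin{itemize}
\item $\hat X$ is smooth and symplectic, $\hat\pi:\hat X\to B$ is a projective Lagrangian fibration with integral fibers, and $\hat\cG$ is a flat gerbe which is trivial on every fiber.
\item The twisted Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf $\cP$ on $X\times_B\hat X$, which is flat over both factors.
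\item The sheaf $\cP$ induces an equivalence $D^b(\hat X,\hat\cG)\simeq D^b(X,\cG)$ and an isomorphism $K^*(\hat X,\hat\cG)\simeq K^*(X,\cG)$ of twisted topological $K$-theory.
\end{itemize}
\end{theorem}

No section, principal polarization or family of curves is assumed. We do not treat reducible or non-reduced fibers. Some restriction on the fibers is to be expected, since the natural dual of a fibration of generalized Kummer type is a singular orbifold \cite{kim}.\\

The key point is that the moduli space $M$ of candidate sheaves on one fiber has dimension $d\le g$, where $g=\dim B$. After reduction modulo $p$, quantization gives a degeneration of the Frobenius twist of $M$ into a thickening of $M$ itself. The thickening has multiplicity at most $p^g$. On the other hand, the degeneration multiplies the degree of a $d$-dimensional subvariety by at least a constant times $p^d$. Letting $p$ grow gives $d\le g$.

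The use of such quantizations to construct derived equivalences goes back to Bezrukavnikov and Kaledin \cite{bk1},\cite{bk2}, and we rely on the refinements in \cite{bv},\cite{bktv}. The degeneration is modeled on the relation between flat connections and Higgs bundles in characteristic $p$ \cite{bb},\cite{gro}. A quantization of the required kind exists only if the symplectic form is locally exact modulo $p$, and this fails already for ordinary K3 surfaces. We get around this by changing the formal neighborhood of the fiber while keeping the fiber fixed.\\

Section \ref{prelim} collects background on Lagrangian fibrations, moduli of sheaves and quantization. Section \ref{dimsec} proves the dimension bound (Theorem \ref{dim}). In Section \ref{tsec} we define T-duality and prove the existence of T-duals (Theorem \ref{exist}). Section \ref{trans} deduces the isomorphisms in twisted $K$-theory and cohomology, and Section \ref{ex} specializes to principally polarized fibrations and to compact hyperk\"ahler manifolds. The two technical steps in the reduction modulo $p$ are proved in Appendices \ref{appa} and \ref{appb}.

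\section{Preliminaries}\label{prelim}

\subsection{Lagrangian fibrations}

By a {\em Lagrangian fibration} we mean a flat projective morphism $\pi:X\to B$ with connected fibers between smooth connected quasi-projective complex varieties of dimensions $2g$ and $g$, together with an algebraic symplectic form $\sigma$ on $X$ vanishing on the general fiber. From now on all fibers $X_b$ are assumed integral. We fix a relatively ample line bundle $H$. Let $B^\circ$ be the locus of smooth fibers, which are abelian varieties, and let $\Lambda=R^1\pi_*\QQ|_{B^\circ}$. We use the following facts.

\begin{itemize}
\item[(L1)] The sheaves $R^i\pi_*\cO_X$ are locally free \cite{mat},\cite{sch}. Hence their formation commutes with base change.
\item[(L2)] There is a smooth commutative group scheme $P\to B$ with connected fibers acting on $X$, and the smooth locus of $\pi$ is a $P$-torsor \cite[Theorem 2]{af}. Its Lie algebra is $T^*B$, acting by Hamiltonian vector fields. The canonical form on $T^*B$ descends to an algebraic symplectic form on $P$, for which torsion sections are Lagrangian.
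\item[(L3)] We have $R\pi_*\QQ\simeq\bigoplus_i IC(\wedge^i\Lambda)[-i]$, where $IC$ is normalized to restrict to the given local system in degree $0$. This is Ng\^o's support theorem \cite{ngo}, which applies here by \cite{anf}.
\item[(L4)] The set of $b$ for which $X_b$ contains a $P_b$-orbit of dimension less than $\ell$ has dimension less than $\ell$. Indeed the dimension of the orbit of $x$ is the rank of $d\pi_x$, so this is generic smoothness.
\end{itemize}

\begin{lemma}\label{rigid}
If a line bundle on $X$ has $c_1=0$ on the general fiber, then its Chern class is torsion on every fiber. A birational map over $B$ between Lagrangian fibrations with integral fibers is an isomorphism, provided it identifies two relatively ample classes on the general fiber up to a positive factor.
\end{lemma}
\begin{proof}
By (L3), $H^2(X_b,\QQ)$ is the sum of $\mathcal H^0IC(\wedge^2\Lambda)_b$ and $\mathcal H^1IC(\Lambda)_b$. As $\Lambda\simeq\wedge^{2g-1}\Lambda$, the second group is also a summand of $H^{2g}(X_b,\QQ)=\QQ$, distinct from the summand $\mathcal H^0IC(\wedge^{2g}\Lambda)_b=\QQ$. So it vanishes, and $H^2(X_b,\QQ)$ injects into the cohomology of a nearby smooth fiber. This proves the first statement.

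A birational map as in the second statement is an isomorphism in codimension one, because both canonical bundles are trivial. By the first statement it takes a relatively ample class to a relatively ample class, so it is an isomorphism.
\end{proof}

\subsection{Sheaves on the fibers}\label{sheaves}

We write $K^0$ and $K_0$ for the Grothendieck groups of algebraic vector bundles and of coherent sheaves, both tensored with $\QQ$. For a quasi-projective scheme over a field, $K^0$ is graded by {\em weight}, the Adams operation $\psi^n$ acting by $n^j$ in weight $j$. Multiplication by a class of weight $j$ lowers the dimension filtration of $K_0$ by $j$. Through the Chern character we regard characteristic classes as elements of $K^0$. Set
\[
\theta=\log[H],\qquad t=\mathrm{td}(T_X)^{1/2}=1+t_1+t_2+\cdots .
\]
The letter $w$ will range over the monomials $\theta^at_i$ of weight $|w|=a+i\le g$. For a sheaf $F$ on a fiber put
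\[
\langle F,w\rangle=\chi(F\cdot w t^{-1}).
\]
On a smooth fiber $t=1$. By flatness it follows that $\langle\cO_{X_b},w\rangle=0$ for all $b$ and all $w\neq\theta^g$. If $|w|=g$, then $\langle F,w\rangle=\mathrm{rk}(F)\langle\cO_{X_b},w\rangle$ for every $F$, since $X_b$ is integral.

\begin{definition}
Let $M_b$ be the moduli space of torsion free sheaves $F$ of rank one on $X_b$ such that $\langle F,w\rangle=0$ whenever $|w|<g$.
\end{definition}

From the expansion
\begin{equation}\label{expand}
[H^n]=\sum_{a,i}\frac{n^a}{a!}\,\theta^at_i\,t^{-1}
\end{equation}
these sheaves have Hilbert polynomial $\chi(H|_{X_b})\,n^g$. They are all stable, so $M_b$ is a projective scheme, and its construction works in families and in mixed characteristic \cite{sim},\cite{lan}. The structure sheaf of a smooth point is a perfect complex having Euler pairing $1$ with $F$. So there is a universal sheaf $\mathcal F$ on $X_b\times M_b$ \cite[Section 4.6]{hl}. For $u\in K^0(X_b)$ let
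\[
\lambda(u)=R\pr_{2*}(\mathcal F\cdot u),\qquad \mu_w=c_1\lambda(wt^{-1})\in\Pic(M_b)\otimes\QQ .
\]

\begin{lemma}\label{ample}
There are $c_w\in\QQ$ such that $\Theta=\sum_{|w|<g}c_w\mu_w$ is ample on $M_b$.
\end{lemma}
\begin{proof}
The construction of $M_b$ by geometric invariant theory shows that
\begin{equation}\label{git}
m^{-g}c_1\lambda(H^m)-n^{-g}c_1\lambda(H^n)
\end{equation}
is ample for $m\gg n\gg0$. By (\ref{expand}) this is a combination of the $\mu_w$, and $\mu_{\theta^g}$ cancels. Let $w\ne\theta^g$ have weight $g$, so that $\langle\,\cdot\,,w\rangle$ vanishes identically. On a smooth projective curve $E\to M_b$, Riemann--Roch gives
\[
\deg_E\mu_w=\langle R\pr_{1*}\mathcal F_E,w\rangle-\chi(\cO_E)\langle F,w\rangle=0 .
\]
So these terms are numerically trivial and can be dropped.
\end{proof}

\subsection{Quantization in characteristic $p$}\label{quant}

Let $k$ be algebraically closed of characteristic $p>2$. A prime denotes the Frobenius twist, and $\Fr:V\to V'$ is the relative Frobenius. A {\em restricted symplectic structure} on a smooth variety $V$ of dimension $2g$ is a section $[\eta]$ of $\Omega^1_V/d\cO_V$ such that $d\eta$ is symplectic.

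The crystalline differential operators on $V$ form an Azumaya algebra on $T^*V'$. Restricting it to the graph of $s^p\eta'$ gives an Azumaya algebra $\cD$ on $V'\times\Spec k[s]$. If $\eta$ is changed by $df$, the two algebras are identified by $\partial\mapsto\partial+s\,\partial(f)$, so $\cD$ depends only on $[\eta]$. At $s=0$ it is $\End(\Fr_*\cO_V)$.

Put $h=s^{-1}$. Let $A_h$ be the restricted Weyl algebra over $k[[h]]$, with generators $x_i,y_i$ for $1\le i\le g$, nontrivial commutators $[y_i,x_i]=h$, and relations $x_i^p=y_i^p=0$. Let $A_0=A_h/h$. Let $G$ be the automorphism group scheme of $A_h$ over $k$, and let $G_0$ be the group scheme of automorphisms of $A_0$ preserving $[\sum y_idx_i]$. The following results are stated together in \cite[Sections 1.7 and 2.1]{bv}.

\begin{theorem}[\cite{bk2},\cite{bv}]\label{bvthm}
\begin{itemize}
\item[(a)] The map $V\to V'$, with its class $[\eta]$, is the bundle with fiber $\Spec A_0$ associated to a $G_0$-torsor of frames on $V'$.
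\item[(b)] The map $G\to G_0$ is surjective, and its kernel is the group of inner automorphisms. The reduced subgroup $G_0^0$ of $G_0$ is the stabilizer of the origin, and $G_0/G_0^0=\Spec A_0$.
\item[(c)] Over $V'((h))$, the algebra $\cD$ is associated to the torsor of frames through the natural action of $G_0$ on the corresponding matrix algebra $D$ over $k((h))$ for $\Spec A_0$.
\item[(d)] Let $U$ be the irreducible $(A_h[h^{-1}],D)$-bimodule. The projective action of $G$ on $U$ preserves a $k[[h]]$-lattice $U_0$.
\end{itemize}
\end{theorem}

The group $G_0^0$ is the semidirect product of $\mathrm{Sp}_{2g}$ with a unipotent group. The latter is connected, since conjugation by homotheties contracts it to the identity.

\section{The dimension of the dual fibers}\label{dimsec}

\begin{theorem}\label{dim}
For every $b\in B$ we have $\dim M_b\le g$.
\end{theorem}

We fix $b$ throughout this section, and write $Z=X_b$, $M=M_b$ and $d=\dim M$.

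\subsection{Reduction modulo $p$}

Choose a finitely generated ring $R_0\subset\CC$, containing $1/2$, over which $X\to B$, $b$, $H$, $M$ and $\mathcal F$ are defined. After enlarging $R_0$ we may assume that the geometric fibers of $\pi$ are integral, that (L1) holds, that $M$ is flat over $R_0$, and that $\Theta$ is relatively ample. Then the following numbers are the same in all geometric fibers over $\Spec R_0$:
\begin{itemize}
\item the dimension $d$;
\item the degree $\kappa=\Theta^d\cdot[M]$, where the $d$-dimensional components of $M$ are counted with their multiplicities;
\item a positive integer $\nu$ such that all $\nu c_w\mu_w$ are classes of line bundles.
\end{itemize}

\begin{proposition}\label{model}
After a further enlargement of $R_0$, the following holds for every homomorphism from $R_0$ to an algebraically closed field $k$ of characteristic $p>0$. Write $Z$ for $Z_k$.
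\begin{itemize}
\item[(i)] There is a formal scheme $\mathfrak Y$ with a restricted symplectic structure, glued from completions of restricted symplectic varieties. It has global functions $z_1,\dots,z_g$ generating an ideal of definition with zero scheme $Z$, and $T_{\mathfrak Y}|_Z\simeq T_X|_Z$.
\item[(ii)] Let $Z_1\subset\mathfrak Y$ be defined by $z_1^p=\dots=z_g^p=0$, and let $\phi:Z_1\to Z'$ be the restriction of the Frobenius of $\mathfrak Y$. There are a connected \'etale neighborhood $T$ of $0\in\Spec k[s]$ and a vector bundle $N$ on $Z'\times T$ such that $\cD|_{Z'\times T}\simeq\End(N)$ and $N|_{Z'\times0}\simeq\phi_*\cO_{Z_1}$.
\end{itemize}
\end{proposition}

Parts (i) and (ii) are proved in Appendices \ref{appa} and \ref{appb}. For the rest of the section we work over such a field $k$. Classes on $Z$ and $M$ and their twists on $Z'$ and $M'$ are given the same names. With this convention, pullback along $\Fr:Z\to Z'$ is $\psi^p$.

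The map $\phi$ is finite and flat of degree $p^{2g}$. Put $a=[\phi_*\cO_{Z_1}]\in K^0(Z')$. The bundle $\Fr^*\Fr_*\cO_{\mathfrak Y}$ is filtered by powers of the ideal of the diagonal, and the associated graded is the $p$-truncated symmetric algebra of $\Omega^1_{\mathfrak Y}$. In terms of the Chern roots $x_j$ of $T_X$ this gives
\[
\psi^pa=\prod_j\frac{1-e^{-px_j}}{1-e^{-x_j}}=p^{2g}\,(t/\psi^pt)^2 .
\]
Let $\psi^{1/p}$ be the inverse of $\psi^p$. The square root of $a$ of positive rank is $v=p^g\psi^{1/p}(t)\,t^{-1}$, and therefore
\begin{equation}\label{scale}
v\cdot\psi^{1/p}(wt^{-1})=p^{\,g-|w|}\,wt^{-1}.
\end{equation}
Since $T_X$ is self-dual, so is $a$.

Choose a point over $s=\infty$ on the smooth compactification of $T$. Its complete local ring $R$ is a discrete valuation ring, finite over $k[[h]]$, with residue field $k$. Let $K$ be its fraction field. Then $N$ gives a bundle $N_K$ on $Z'_K$, and we put
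\[
v_K=\big(a\,[N_K]/[N_K^*]\big)^{1/2}\in K^0(Z'_K).
\]
The same formula defines a class on $Z'\times T$ which equals $v$ over $0$. Hence $v_K$ is algebraically equivalent to $v$.

\subsection{A degeneration of the category of sheaves}

The category in the next proposition is the twistor quantization of \cite{bktv}. We derive it from Theorem \ref{bvthm}, because we need it over the singular scheme $Z'$ and we need to know its effect on Grothendieck groups. For a scheme of finite type over $R$, let $\mathrm{sp}$ denote the specialization map from $K_0$ of the generic fiber to $K_0$ of the special fiber.

\begin{proposition}\label{cat}
There is a stack of categories $\cQ$ on $Z'\times\Spec R$ with the following properties.
\begin{itemize}
\item[(Q1)] \'Etale locally, $\cQ$ is the category of modules over an algebra which is locally free of rank $p^{2g}$. The transition functors are given by bimodules which are locally free of rank one on each side.
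\item[(Q2)] Over $k$ it is the category of sheaves $F$ on $Z_1$, the underlying $\cO$-module being $\phi_*F$. Over $K$ it is the category of sheaves $F$ on $Z'_K$, the underlying $\cO$-module being locally $F^{\oplus p^g}$.
\item[(Q3)] Let $S$ be of finite type over $R$, and let $\cM$ be an $R$-flat coherent object of $\cQ$ on $Z'\times S$. Then
\[
[\phi_*\cM_k]=\mathrm{sp}\big(v_K\cdot[\cM_K]\big)\quad\text{in }K_0(Z'\times S_k).
\]
\end{itemize}
\end{proposition}
\begin{proof}
Let $\tilde G$ be the group of pairs consisting of an element of $G$ and an automorphism of $U_0$ implementing it. The group scheme $A_h^\times$ acts on $U$ by left multiplication and preserves $U_0$ up to scalars. It is reduced and connected, so it preserves $U_0$. By Theorem \ref{bvthm}(b) we get an extension
\[
1\to A_h^\times\to\tilde G\to G_0\to1 .
\]
Modulo $1+hA_h$, this is an extension of $G_0$ by $A_0^\times=\mathrm{Map}(G_0/G_0^0,\GG_m)$. By Shapiro's lemma it corresponds to a central extension of $G_0^0$ by $\GG_m$. This splits, because $G_0^0$ is a smooth connected linear group with trivial Picard group. Fix a splitting modulo $1+hA_h$.

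Let $\mathcal T\to Z'$ be the torsor of frames of $\phi$. Its local lifts to $\tilde G$-torsors form a gerbe. The splitting gives a global lift modulo $1+hA_h$. Over an affine open set $V$ it extends to a lift to $\tilde G$, as the obstructions lie in coherent cohomology. Each lift gives an $\cO(V)[[h]]$-algebra $\mathcal A_V$, the twist of $A_h$. Two lifts give a bimodule, locally free of rank one, and these bimodules compose compatibly. We obtain a stack of categories on the formal scheme $Z'[[h]]$, which modulo $h$ is the category of sheaves on $Z_1$.

The twists of $U$ give compatible Morita equivalences between $\mathcal A_V[h^{-1}]$ and $\cD$. Extend scalars to $R$ and compose with the Morita equivalence given by $N_K$. We can then glue the formal category to the category of sheaves on $Z'_K$, and this defines $\cQ$. The free $\mathcal A_V$-module corresponds to a projective module of rank $p^g$ over $(\cO(V)\hat\otimes R)[h^{-1}]$. By \cite[Section 5.4]{gr}, this module is defined on the generic fiber of an \'etale neighborhood of $V$ in $V\times\Spec R$. Formal gluing of its endomorphism algebra with $\mathcal A_V$ gives (Q1) and (Q2).

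For (Q3), let $\TT\subset\mathrm{Sp}_{2g}$ be a maximal torus and consider $q:\mathcal T/\TT\to Z'$. This map is the composite of an iterated affine bundle, a flag bundle and the finite flat map $\phi$. So $q^*$ is injective on $K_0$, also after taking the product with $S_k$, and it suffices to prove (Q3) after applying $q^*$.

As $\TT$ is linearly reductive, our splitting lifts to a homomorphism $\TT\to\tilde G$, unique up to conjugation by $1+hA_h$. It gives weight decompositions of $A_h$ and $U$. These define a global algebra $\mathcal A$ and a bimodule $\mathcal U$ over $\mathcal T/\TT$, and $q^*\cQ$ is the category of $\mathcal A$-modules. Over $K$ we have
\[
\mathcal A_K=\End(\mathcal V),\qquad \mathcal U=\mathcal V\otimes q^*N_K^*
\]
for a bundle $\mathcal V$ of rank $p^g$. The $\mathcal A_K$-module attached to a sheaf $F$ is $\mathcal V\otimes q^*F$.

Since $A_h$ and $A_0$ have the same character, $[\mathcal V][\mathcal V^*]=q^*a$. Some element of $\mathrm{Sp}_{2g}$ acts on $\TT$ by inversion. By the uniqueness of the lift, the character of $U$ is therefore self-dual, which gives $[\mathcal V]/[\mathcal V^*]=q^*([N_K]/[N_K^*])$. Multiplying the two equalities and taking square roots, we find $[\mathcal V]=q^*v_K$. Thus the sheaf underlying $q^*\cM$ is $R$-flat, has generic fiber of class $q^*(v_K[\cM_K])$, and has special fiber $q^*\phi_*\cM_k$.
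\end{proof}

Call a coherent object of $\cQ$ over a field {\em elementary} if its underlying $\cO$-module is torsion free of rank $p^g$. Over $K$ these are the torsion free sheaves of rank one on $Z'$. Over $k$ they are the torsion free sheaves of rank one on $Z\subset Z_1$. Indeed $Z\to Z'$ has degree $p^g$, so such an object has length one at the generic point, and it has no embedded points.

\begin{lemma}\label{moduli}
Elementary objects have a moduli space $\mathfrak M$, an algebraic space locally of finite type over $R$. It satisfies the valuative criterion of properness.
\end{lemma}
\begin{proof}
Flat families of coherent objects of $\cQ$ form an algebraic stack, by Artin's criteria \cite{art}. The verification is the same as for coherent sheaves on a projective scheme. Limit preservation and the Schlessinger conditions are local, so they follow from (Q1). Deformations and obstructions are given by Ext groups, and these are computed from coherent Ext sheaves on a projective scheme.

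Only the effectivity of formal objects needs a further argument. Push the free modules forward from finitely many affine \'etale charts and take a large coherent subobject $\mathcal E$ of the sum. Locally, $\mathcal E$ has the free module as a summand. A formal coherent object $\cM$ is then a quotient of $\mathcal E\otimes\mathcal{H}om(\mathcal E,\cM)$, which is algebraizable by Grothendieck's existence theorem. Repeating this with the kernel presents $\cM$ as the cokernel of a map between algebraizable objects. The map is algebraizable by the theorem on formal functions.

Being elementary is an open condition, and elementary objects have only scalar endomorphisms. Rigidifying by $\GG_m$ gives $\mathfrak M$.

Now let $R_1$ be a discrete valuation ring over $R$, with uniformizer $\varpi$, and let $\mathcal N$ be an elementary object over its fraction field. Let $\xi$ be the generic point of the closed fiber of $Z'\times\Spec R_1$. Every nonzero object over the residue field of $\xi$ has dimension at least $p^g$. So every lattice in $\mathcal N$ at $\xi$ has simple reduction modulo $\varpi$, and all such lattices are homothetic.

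Choose one lattice $\mathcal N_\xi$, and let $\cM=\mathcal N\cap\mathcal N_\xi$. It is coherent. Indeed, locally $\mathcal N$ embeds in $E[\varpi^{-1}]$ for a free $\cO$-module $E$ with $E_\xi=\mathcal N_\xi$, and then $\cM\subset E$. Moreover $\cM/\varpi$ embeds in $\mathcal N_\xi/\varpi$, so it is elementary. Conversely, every flat extension with torsion free closed fiber is such an intersection. This proves existence and uniqueness of limits.
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Theorem \ref{dim}]
Let $S_K$ be a $d$-dimensional irreducible component of $M'_K\subset\mathfrak M_K$, with its reduced structure. Let $S$ be its closure in $\mathfrak M$.

Every closed point of $S_k$ is the limit $F_0$ of a point $F$ of $S_K$ over a finite extension of $R$. By (Q3), (\ref{scale}) and the algebraic equivalence of $v_K$ and $v$,
\[
\langle F_0,w\rangle=\chi\big(\phi_*F_0\cdot\psi^{1/p}(wt^{-1})\big)=p^{\,g-|w|}\langle F,w\rangle .
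\]
So $S_k$ is supported on $M$. In particular $S$ is of finite type, and by Lemma \ref{moduli} it is proper over $R$. Its special fiber has pure dimension $d$. We estimate $\Theta^d\cdot[S_k]$ in two ways.

{\em Upper bound.} The functions $z_1,\dots,z_g$ act on any family of elementary objects over $k$ by scalars. So they define functions on $\mathfrak M_k$, and their $p$-th powers vanish. Their common zero scheme is the moduli space of torsion free sheaves of rank one on $Z$, in which $M$ is open and closed. Hence the length of $\mathfrak M_k$ at a generic point of $M$ is at most $p^g$ times the length of $M$. The components of $S_k$ are components of $M$, and $S_k$ is a closed subspace of $\mathfrak M_k$. Therefore
\begin{equation}\label{upper}
0<\Theta^d\cdot[S_k]\le p^g\kappa .
\end{equation}

{\em Lower bound.} Choose a generically finite surjection $\tilde S\to S$, with $\tilde S$ integral and projective over $R$, over which there is a universal object $\cM$. To obtain it, apply Chow's lemma, trivialize the $\GG_m$-gerbe at the generic point by a finite extension, and blow up so that a twisted sheaf of rank one becomes invertible modulo torsion. Put
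\begin{gather*}
u=\sum_{|w|<g}c_w\,\psi^{1/p}(wt^{-1}),\\
e_K=R\pr_{2*}(\cM_K\cdot v_Ku)\in K^0(\tilde S_K),\qquad
e_k=R\pr_{2*}(\phi_*\cM_k\cdot u)\in K^0(\tilde S_k).
\end{gather*}
Both classes have rank zero. On the reduced special fiber, $c_1(e_k)$ is the pullback of $\Theta$. By (\ref{scale}), $c_1(e_K)$ is numerically equivalent to the pullback of
\[
\Theta_p=\sum_{|w|<g}p^{\,g-|w|}c_w\mu_w .
\]

Apply (Q3) to $\cM\otimes\mathcal E$, where $\mathcal E$ is any $R$-flat coherent sheaf on $\tilde S$. Multiplying by $u$ and pushing forward gives $\mathrm{sp}(e_K\cdot x)=e_k\cdot\mathrm{sp}(x)$ for all $x\in K_0(\tilde S_K)$. Use this $d$ times, starting from the structure sheaf, and take Euler characteristics. For a class $e$ of rank zero on a projective scheme of dimension $d$, the number $\chi(e^d)$ is the degree of $c_1(e)^d$. After dividing by the degree of $\tilde S\to S$ we obtain
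\[
\Theta^d\cdot[S_k]=\Theta_p^d\cdot[S_K].
\]
Now $\Theta_p$ is $p/\nu$ times the class of a line bundle. So this number is an integer multiple of $(p/\nu)^d$, and it is positive. Together with (\ref{upper}) we get
\[
(p/\nu)^d\le p^g\kappa .
\]
This holds for arbitrarily large $p$, while $d$, $\nu$ and $\kappa$ do not depend on $p$. Hence $d\le g$.
\end{proof}

\section{T-duality of Lagrangian fibrations}\label{tsec}

\subsection{Definition and statement}

Given two Lagrangian fibrations $X,\hat X$ over $B$ with integral fibers, let $C=X\times_B\hat X$ be the correspondence space. It is a local complete intersection and is smooth in codimension one, so it is normal and Gorenstein.

\begin{definition}\label{tdual}
Let $\cG,\hat\cG$ be flat gerbes on $X,\hat X$. The pairs $(X,\cG)$ and $(\hat X,\hat\cG)$ are {\em T-dual} if the following conditions hold.
\begin{itemize}
\item[(T1)] The gerbes $\cG,\hat\cG$ are trivial on all fibers.
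\item[(T2)] There is a maximal Cohen--Macaulay sheaf $\cP$ of rank one on $C$, twisted by $\pr_1^*\cG\otimes\pr_2^*\hat\cG^{-1}$.
\item[(T3)] Over $B^\circ$ the fibers of $\hat X$ are smooth and $\cP$ is invertible. For $b\in B^\circ$, the component of $c_1(\cP)$ in $H^1(X_b,\mathbb Z)\otimes H^1(\hat X_b,\mathbb Z)$ is a perfect pairing.
\end{itemize}
\end{definition}

Over $B^\circ$ the sheaf $\cP$ is an isomorphism between the pullbacks of the two gerbes, and (T3) is the Poincar\'e property. The vertical bundle is complex, so its lifting gerbe is trivial. Thus the smooth parts are topologically T-dual in the sense of \cite{bar}.

Let $\cG$ be a $\mu_r$-gerbe on $X$ which is trivial on the fibers. Consider the $\cG$-twisted line bundles $L$ on smooth fibers such that $L^r$ is algebraically trivial. We define $\hat X$ to be the closure of this locus, with its reduced structure, in the relative moduli space of $\cG$-twisted torsion free sheaves of rank one. It is projective over $B$, by \cite{sim} applied to modules over an Azumaya algebra representing $\cG$.

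\begin{theorem}\label{exist}
The map $\hat X\to B$ is a Lagrangian fibration with integral fibers. There is a flat gerbe $\hat\cG$ on $\hat X$ such that the universal twisted sheaf $\cP$ makes $(X,\cG)$ and $(\hat X,\hat\cG)$ T-dual. The sheaf $\cP$ is flat over $X$ and over $\hat X$, and it defines an equivalence $\Phi:D^b(\hat X,\hat\cG)\to D^b(X,\cG)$.
\end{theorem}

\subsection{Proof of existence}

We first assume that $\cG$ is trivial and that $\pi$ has a section. Then there is an untwisted universal sheaf $\cP$, flat over $\hat X$. Write $F_y$ for the sheaf corresponding to $y\in\hat X$. The variety $\hat X$ is irreducible of dimension $2g$. The numbers $\langle F_y,w\rangle$ are constant in $y$, so $\hat X_b\subset M_b$. By Theorem \ref{dim}, every $\hat X_b$ has pure dimension $g$. The group scheme $P$ acts trivially on $\hat X$, since it does so over $B^\circ$. That is, each $F_y$ is invariant under $P_b$.

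The use of translation invariance in the next lemma follows \cite{ari},\cite{af}.

\begin{lemma}\label{support}
The set $W=\{(y,y')\in\hat X\times\hat X:\Ext^*_X(F_y,F_{y'})\neq0\}$ has dimension at most $2g$.
\end{lemma}
\begin{proof}
Clearly $W\subset\hat X\times_B\hat X$. Take a component of $W$ whose image in $B$ has dimension $\ell$, and a general point $b$ of the image. Let $O$ be a closed $P_b$-orbit in $X_b$. It is an abelian variety, and $\dim O\ge\ell$ by (L4). We show that for each $y\in\hat X_b$ the fiber $W_y$ has dimension at most $g-\ell$. The component then has dimension at most $\ell+g+(g-\ell)$.

If $F|_O$ is locally free and nonzero, put
\[
\delta(F)=\det(F|_O)/\mathrm{rk}(F|_O)\in\Pic(O)\otimes\QQ .
\]
This applies to every $F_{y'}$, by invariance. Let $y'\in W_y$. The Koszul resolution of $X_b$ in $X$ shows that some group $\Ext^j_{X_b}(F_y,F_{y'})$ is nonzero. The group of elements of $P_b$ together with lifts to $F_y$ and $F_{y'}$ is a central extension of $P_b$ by $\GG_m^2$. It is connected and solvable, so it has an eigenvector in this Ext group. Twisting by the inverse of the corresponding character makes $\mathcal{H}om(F_y|_O,F_{y'}|_O)$ a $P_b$-equivariant bundle. Equivariant line bundles on $O$ come from characters of the stabilizer, so there are only countably many. Thus $\delta$ takes countably many values on $W_y$.

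Choose a locally closed subvariety $E\subset P_b$ of dimension $\ell$ whose orbit map to $O$ is quasi-finite. For $x\in E$ put $L_x=x^*H\otimes H^{-1}$. As $H|_O$ is ample, the map $x\mapsto L_x|_O$ has finite fibers. Consider the morphism
\[
W_y\times E\to M_b,\qquad (y',x)\mapsto F_{y'}\otimes L_x .
\]
Since $\delta(F_{y'}\otimes L_x)=\delta(F_{y'})+L_x|_O$, its fibers are countable, hence finite. Theorem \ref{dim} gives $\dim W_y+\ell\le g$.
\end{proof}

We now apply the method of \cite{bm},\cite{bkr}. It rests on two facts about a complex of finite free modules $0\to E_n\to\dots\to E_0\to0$ over the local ring of a variety, with nonzero homology of finite length. First, $n$ is at least the dimension of the ring. Second, if equality holds and $H_0(E)$ is the residue field, then the ring is regular and $E$ resolves the residue field. See \cite[Section 5]{bm} and \cite{bi}.

\begin{proposition}\label{equiv}
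The variety $\hat X$ is smooth, and $\Phi$ is an equivalence.
\end{proposition}
\begin{proof}
The groups $\Ext^*_X(F_y,F_{y'})$ are the fibers of a perfect complex on $\hat X\times\hat X$ with support $W$. Off the diagonal they vanish in degree $0$ by stability, and in degree $2g$ by Serre duality. By the first fact, a component of $W$ not contained in the diagonal would have codimension at most $2g-2$. This contradicts Lemma \ref{support}, so $W$ is the diagonal.

Let $\Psi$ be the left adjoint of $\Phi$ and let $E=\Psi\Phi(\cO_y)$. We have $\Ext^i(E,\cO_{y'})=\Ext^i_X(F_y,F_{y'})$. So $E$ is supported at $y$, is locally a free complex in homological degrees $0,\dots,2g$, and has cyclic $H_0$. If $H_0(E)\neq\cO_y$, then the counit $E\to\cO_y$ lifts to a subscheme of length two. By adjunction, the corresponding first order deformation of $F_y$ as a sheaf on $X$ is trivial. This is impossible, because $\hat X$ is a subscheme of the relative moduli space and a family of sheaves determines its map to $B$. By the second fact, $\hat X$ is smooth at $y$ and $E\simeq\cO_y$. Hence the counit is an isomorphism and $\Phi$ is fully faithful.

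As $\omega_X$ is trivial, the left and right adjoints of $\Phi$ differ by a line bundle on $\hat X$. They therefore have the same kernel, and the image of $\Phi$ is an orthogonal direct summand of $D^b(X)$. This category is indecomposable because $X$ is connected. So $\Phi$ is an equivalence.
\end{proof}

\begin{proposition}\label{lagr}
The map $\hat\pi:\hat X\to B$ is a Lagrangian fibration with integral fibers.
\end{proposition}
\begin{proof}
It is an equidimensional map of smooth varieties, so it is flat. The equivalence $\Phi$ identifies the categories of complexes supported on $\hat X_b$ and on $X_b$. The periodic cyclic homology of the latter is $H^*(X,X-X_b;\CC)$, graded modulo $2$ \cite{kel},\cite{wei}. So $X_b$ and $\hat X_b$ have the same total Betti number.

The smooth fibers of $X$ and $\hat X$ are isogenous through $H$. By the decomposition theorem and (L3), $R\pi_*\QQ$ is therefore a direct summand of $R\hat\pi_*\QQ$. Comparing stalks shows that the two are isomorphic. In particular $H^{2g}(\hat X_b,\QQ)=\QQ$, so $\hat X_b$ is irreducible.

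Consider $\varphi:P\to\hat X$, $x\mapsto x^*H\otimes H^{-1}$. On Lie algebras it is a map $\Omega^1_B\to R^1\pi_*\cO_X$. The map $\alpha\mapsto\pi_*(\alpha\wedge\sigma\wedge c_1(H)^{g-1})$, defined by relative duality, goes the other way. Their composite is a nonzero constant, as one checks on the smooth fibers. So $\varphi$ is unramified. Its source and target are smooth of dimension $2g$, so it is \'etale.

Each $\hat X_b$ thus has a smooth point. Being irreducible and Cohen--Macaulay, it is integral. Over $B^\circ$ the map $\varphi$ is an isogeny, so by (L2) the symplectic form of $P$ descends to the open set $\varphi(P)$. The complement of this set has codimension at least two. The form therefore extends to a symplectic form on $\hat X$, and it vanishes on the smooth fibers.
\end{proof}

\begin{proposition}\label{cm}
The sheaf $\cP$ is maximal Cohen--Macaulay on $C$ and flat over $X$.
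\end{proposition}
\begin{proof}
The sheaf $\cP$ is flat over $\hat X$ with torsion free fibers, and it is invertible over $B^\circ$. So it is reflexive. By Lemma \ref{rigid}, the map $L\mapsto L^{-1}$ extends to an automorphism $\iota$ of $\hat X$. The reflexive sheaves $\cP^*=\mathcal{H}om(\cP,\cO_C)$ and $(1\times\iota)^*\cP$ agree over $B^\circ$ up to a line bundle from $\hat X$. As $C\to B$ has integral fibers, the same holds on all of $C$. So $\cP^*$ is also flat over $\hat X$ with torsion free fibers.

Suppose there is a point where $\cP$ or $\cP^*$ is not Cohen--Macaulay, and let $z$ be a generic point of this locus. Let $y\in\hat X$ and $b\in B$ be its images. Write
\[
n=\dim\cO_{C,z}=c+e,
\]
where $c\ge1$ is the codimension of $y$ and $e\ge1$ is the codimension of $z$ in its fiber over $\hat X$. The locus is invariant under $P$ acting on $X$. So (L4) gives $e\le\mathrm{codim}_B(b)\le c$. Both $\cP$ and $\cP^*$ have depth at least $c+1$ at $z$.

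Both sheaves are Cohen--Macaulay on the punctured spectrum of the Gorenstein ring $\cO_{C,z}$. Local duality then shows that $H^i_z(\cP)$ is dual to $H^{n+1-i}_z(\cP^*)$ for $2\le i\le n-1$. By assumption one such pair is nonzero. Hence $i\ge c+1$ and $n+1-i\ge c+1$. This gives $n\ge2c+1$, contradicting $e\le c$.

Flatness over $X$ follows, since $X$ is smooth and $C\to X$ is equidimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By proper base change, $\cG$ is trivial \'etale locally on $B$. Also $\pi$ has sections \'etale locally. So Propositions \ref{equiv}--\ref{cm} apply on an \'etale cover of $B$. Two trivializations of $\cG$ differ by an $r$-torsion line bundle. This acts on the local model of $\hat X$ by translation by a torsion section, which preserves the symplectic form. Hence the local forms glue. The universal sheaf exists globally, twisted by the $\GG_m$-gerbe that the moduli stack defines on $\hat X$. The Cohen--Macaulay property, flatness and the invertibility of $\Phi$ are local on $B$, and (T3) holds by construction.

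It remains to show that this $\GG_m$-gerbe comes from a flat gerbe which is trivial on the fibers. Choose a nonzero $\cG$-twisted vector bundle $E$ on $X$. The line bundle
\[
\mathcal L=\det R\pr_{2*}\big(\cP\otimes E^*\otimes(1-H^{-1})^g\big)
\]
on the moduli stack has positive weight $r'$. Its trivializations reduce the gerbe to a $\mu_{r'}$-gerbe. Locally on $B$, normalize $\cP$ along a section of $\pi$. Then $\mathcal L$ becomes a line bundle on $\hat X$, and the class of the $\mu_{r'}$-gerbe is $\pm c_1(\mathcal L)$ modulo $r'$. On a smooth fiber, $E^*(1-H^{-1})^g$ is the class of a zero-cycle, so $\mathcal L$ is algebraically trivial there. By Lemma \ref{rigid}, $c_1(\mathcal L)$ is torsion on every fiber. The fibers have finitely many topological types, so after replacing $\mathcal L$ by a power, this class vanishes on all of them. The resulting flat gerbe $\hat\cG$ satisfies (T1).
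\end{proof}

\section{T-duality transforms}\label{trans}

Let $(X,\cG)$ and $(\hat X,\hat\cG)$ be as in Theorem \ref{exist}. We write $K^*(X,\cG)$ for integral topological $K$-theory, twisted by the Dixmier--Douady class of $\cG$. When $B$ is not compact we use the theory without support conditions.

\begin{theorem}\label{ktheory}
The sheaf $\cP$ induces an isomorphism $K^*(\hat X,\hat\cG)\simeq K^*(X,\cG)$. Moreover $R\hat\pi_*\QQ\simeq R\pi_*\QQ$, so dual fibers have the same Betti numbers. If $B$ is projective, then $H^i(\hat X,\QQ)\simeq H^i(X,\QQ)$ as Hodge structures for all $i$.
\end{theorem}
\begin{proof}
By \cite{mou}, the topological $K$-theory of the dg category of twisted perfect complexes on a complex variety is the twisted topological $K$-theory of the variety. The functor $\Phi$ is given by a kernel, so it is an equivalence of dg categories. This proves the first statement. The second was obtained in the proof of Proposition \ref{lagr}. For the third, (L3) and Saito's decomposition theorem identify both sides with $\bigoplus_jIH^{i-j}(B,\wedge^j\Lambda)$.
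\end{proof}

There is no degree shift because the real dimension of the fibers is even. Theorems \ref{exist} and \ref{ktheory} together prove Theorem \ref{main}.

\section{Examples}\label{ex}

\subsection{Principal polarizations}

\begin{corollary}
Let $X\to B$ be a Lagrangian fibration with integral fibers and a section. Suppose that $H$ restricts to a multiple of a principal polarization on the general fiber. Then the Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf on $X\times_BX$, flat over both factors, which defines an autoequivalence of $D^b(X)$.
\end{corollary}
\begin{proof}
Take $\cG$ trivial. The section makes the universal sheaf untwisted. The principal polarization identifies $X$ with $\hat X$ over $B^\circ$. Under this identification $c_1\lambda(H^n)$ is $-n^{g-1}$ times a fixed positive multiple of $c_1(H)$ on a smooth fiber \cite{muk}. So the relatively ample class (\ref{git}) is a positive multiple of $c_1(H)$ there. By Lemma \ref{rigid}, $X\simeq\hat X$.
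\end{proof}

For Lagrangian families of compactified Jacobians this recovers \cite{ari}, and for the intermediate Jacobian fibration of a general cubic fourfold it recovers the autoduality in \cite{yu}.

\subsection{Compact hyperk\"ahler manifolds}

\begin{corollary}
Let $X$ be a projective irreducible holomorphic symplectic manifold of any deformation type, with a Lagrangian fibration $X\to\mathbb P^g$ whose fibers are integral. Then the dual of its smooth part is compactified by an irreducible holomorphic symplectic manifold $\hat X\to\mathbb P^g$ with a section. The two manifolds have the same Hodge numbers, and $D^b(X)\simeq D^b(\hat X,\hat\cG)$ for a flat gerbe $\hat\cG$.
\end{corollary}
\begin{proof}
Take $\cG$ trivial. The section is $b\mapsto\cO_{X_b}$. By Theorem \ref{ktheory}, the symplectic manifold $\hat X$ has the Hodge numbers of $X$. So $H^*(\hat X,\cO)$ is generated by the conjugate of the symplectic form. By \cite[Proposition A.1]{hn}, $\hat X$ is irreducible holomorphic symplectic.
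\end{proof}

Thus the failure of $X$ to have a section is recorded by a gerbe on $\hat X$. This is the exchange of Chern classes and flux familiar from torus bundles, now valid across the singular fibers.

\appendix

\section{Locally exact neighborhoods of a fiber}\label{appa}

We prove Proposition \ref{model}(i). Shrink $B$ so that it is affine and the ideal $\mathfrak m$ of $b$ is generated by functions $z_1,\dots,z_g$. Let $I=\mathfrak m\cO_X$, and let $\mathfrak X$ be the completion of $X$ along $Z$. The $z_i$ Poisson commute, so $\{I^a,I^c\}\subset I^{a+c-1}$.

The form $\sigma$ pulls back to zero on a resolution of $Z$. Computing with a simplicial resolution, we see that its class in $H^2(Z,\CC)$ vanishes. By \cite[Chapter IV]{har}, this group is the de Rham cohomology of $\mathfrak X$. So for a finite affine cover $\{U_i\}$ there are formal $1$-forms $\eta_i$ and formal functions $\xi_{ij}$ with
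\begin{equation}\label{cech}
\sigma=d\eta_i,\qquad\eta_j-\eta_i=d\xi_{ij},\qquad\xi_{ij}+\xi_{jl}=\xi_{il}.
\end{equation}
These data define a $\GG_a$-torsor on $\mathfrak X$ with a connection of curvature $\sigma$. They may involve all primes in their denominators. We will reglue $\mathfrak X$ so as to remove the denominators.

\subsection{Contact automorphisms}

A {\em chart} over a ring $R_0$ is the $I$-adic completion of a smooth affine $R_0$-scheme, together with a form $\alpha=d\tau+\eta$ on its product with $\GG_a$, where $d\eta$ is symplectic. Isomorphisms of charts are $\GG_a$-equivariant isomorphisms preserving $\alpha$.

Suppose an equivariant automorphism $\gamma$ is the identity modulo $I^m$, with $m\ge2$. Then $\gamma^*-1$ is a derivation $V$ modulo $I^{2m}$, and
\begin{equation}\label{cartan}
\gamma^*\alpha\equiv\alpha+i_Vd\alpha+d(\alpha(V))\pmod{I^{2m-1}}.
\end{equation}
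By formal smoothness, every invariant derivation with values in $I^m$ arises in this way. For $n\ge4$, let $\Gamma^n$ be the sheaf of automorphisms of a chart which are the identity modulo $I^{n-1}$ and have $\alpha(V)\in I^n$.

\begin{lemma}\label{moser}
Over any base ring the following hold.
\begin{itemize}
\item[(a)] If $\alpha'\equiv\alpha$ modulo $I^m$ with $m\ge2$, then the two charts are isomorphic by a map which is the identity modulo $I^m$.
\item[(b)] For $n\ge4$, the map $\gamma\mapsto\alpha(V)$ is an isomorphism $\Gamma^n/\Gamma^{n+1}\simeq I^n/I^{n+1}$. It is unchanged by conjugation with maps that are the identity on the base modulo $I^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Choose $V$ with $\alpha'(V)=0$ and $i_Vd\alpha'=\alpha-\alpha'$. By (\ref{cartan}) this reduces the error to $I^{2m-1}$. Iterate.

(b) The map is additive modulo $I^{2n-3}\subset I^{n+1}$. If $\alpha(V)\in I^{n+1}$, then (\ref{cartan}) shows that $V$ has values in $I^n$. So the kernel is $\Gamma^{n+1}$. Given $f\in I^n$, choose $V$ with $\alpha(V)=f$ and $i_Vd\alpha=-df$. A corresponding $\gamma$ preserves $\alpha$ modulo $I^{2n-3}$, and we correct it using (a). Finally, conjugation acts on $\alpha(V)$ by pullback.
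\end{proof}

\subsection{Unobstructedness over $\CC$}

On $\mathfrak X$ with the structure (\ref{cech}), the exponential map identifies $\Gamma^n$ with the Lie algebra $I^n$ under the Poisson bracket.

\begin{lemma}\label{unobs}
The map $H^1(\Gamma^4/\Gamma^{n+1})\to H^1(\Gamma^4/\Gamma^n)$ is surjective for $n\ge4$. If $J$ is the twist of $I$ by a $\Gamma^4$-torsor, then $H^0(J/J^{n+1})\to H^0(J/J^n)$ is surjective for all $n\ge1$.
\end{lemma}
\begin{proof}
The derived sections of a sheaf of Lie algebras form a dg Lie algebra. For a nilpotent sheaf, its Maurer--Cartan elements modulo gauge equivalence classify torsors under the exponential group \cite{hin}. Recall that a dg Lie algebra is homotopy abelian if it maps to a homotopy abelian one injectively on cohomology. The same holds if it receives a map from one which is surjective on cohomology \cite[Section 4.2]{kkp}.

Let $\Delta\subset B^\circ$ be a small ball. The abelian subalgebra $\pi^{-1}\cO_\Delta$ of $\cO_{\pi^{-1}\Delta}$ induces a surjection on cohomology, by Hodge theory on the fibers. So $R\Gamma(\pi^{-1}\Delta,\cO)$ is homotopy abelian. By (L1) and flatness, $H^*(X,I^a)=\mathfrak m^aH^*(X,\cO)$, and this injects into $H^*(\pi^{-1}\Delta,\cO)$. Hence $R\Gamma(X,I)$ is homotopy abelian, and then so is $\mathfrak g=R\Gamma(X,I/I^{n+1})$.

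Filter $\mathfrak g$ by $F^a=R\Gamma(I^{a+1}/I^{n+1})$, so that $[F^a,F^c]\subset F^{a+c}$. This filtration is finite and each $H^*(F^a)\to H^*(\mathfrak g)$ is injective. So there is a filtered contraction of $\mathfrak g$ onto its cohomology. Homotopy transfer gives a filtered $L_\infty$ map $\rho:H^*(\mathfrak g)\to\mathfrak g$, which is a quasi-isomorphism on each graded piece. All transferred brackets vanish because $\mathfrak g$ is homotopy abelian.

By the filtered Goldman--Millson theorem \cite{dr}, $\rho$ identifies the first map of the lemma with the linear map $H^1(I^4/I^{n+1})\to H^1(I^4/I^n)$. This is surjective.

For the second statement, represent the torsor modulo $\Gamma^{n+1}$ by $\rho_*(x)$ with $x\in H^1(F^3)$. The complex $(\mathfrak g,d+[\rho_*(x),\,\cdot\,])$ computes the cohomology of $J/J^{n+1}$. The linear term of $\rho$ twisted by $x$ is a filtered quasi-isomorphism to this complex from $H^*(\mathfrak g)$ with zero differential. The surjectivity follows.
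\end{proof}

\subsection{Construction of $\mathfrak Y$}

Choose algebraic $\bar\eta_i$ and $\bar\xi_{ij}$ congruent to $\eta_i$ and $\xi_{ij}$ modulo $I^5$. They satisfy (\ref{cech}) modulo $I^4$. Enlarge $R_0$ so that these data and congruences are defined over $R_0$, the forms $d\bar\eta_i$ are nondegenerate along $Z$, and the modules $H^i(Z_{R_0},\cO)$ are free. No further enlargement is made in this appendix.

The forms $\bar\eta_i$ define charts over $R_0$. By Lemma \ref{moser}(a) there are isomorphisms $\gamma_{ij}$ between them on overlaps, congruent modulo $I^4$ to the translations given by the $\bar\xi_{ij}$. They satisfy the cocycle condition modulo $\Gamma^4$.

Suppose they satisfy it modulo $\Gamma^n$. By Lemma \ref{moser}(b), the defect defines a class in
\[
H^2(Z_{R_0},I^n/I^{n+1})=H^2(Z_{R_0},\cO)\otimes\mathfrak m^n/\mathfrak m^{n+1}.
\]
Over $\CC$, Lemma \ref{moser}(a) identifies our charts with those of $\mathfrak X$. The $\gamma_{ij}$ then become a cocycle with values in $\Gamma^4/\Gamma^n$, and our class becomes the obstruction to lifting it to $\Gamma^4/\Gamma^{n+1}$. This obstruction vanishes by Lemma \ref{unobs}. The displayed module is free over $R_0\subset\CC$, so the class already vanishes over $R_0$. We can therefore correct the $\gamma_{ij}$ by sections of $\Gamma^n$ over $R_0$, so that the cocycle condition holds modulo $\Gamma^{n+1}$.

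In the limit the charts glue to a formal scheme $\mathfrak Y$ over $R_0$. It carries a $\GG_a$-torsor with a connection of symplectic curvature, and modulo $I^3$ it agrees with the original data. In particular $T_{\mathfrak Y}|_Z\simeq T_X|_Z$, and the $z_i$ are defined on $\mathfrak Y$ modulo $I^3$. The obstructions to extending them lie in the free modules $H^1(Z_{R_0},I^n/I^{n+1})$. They vanish over $\CC$ by Lemma \ref{unobs}, so they vanish over $R_0$. After base change to $k$, the classes $[\bar\eta_i]$ give a restricted symplectic structure. This proves Proposition \ref{model}(i).

\section{Splitting the algebra of differential operators}\label{appb}

We prove Proposition \ref{model}(ii). The formal scheme $\mathfrak Y$ need not be algebraizable, so we move the problem back to the original family $X\to B$.

\subsection{A Brauer class attached to a connection}

For a flat morphism $V\to S$ with cotangent complex $L_{V/S}$, put
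\[
\mathcal H(V/S)=H^1\big(V,[\cO_V\to L_{V/S}]\big).
\]
For a local complete intersection morphism with geometrically reduced fibers we have $L_{V/S}=\Omega^1_{V/S}$. In that case $\mathcal H(V/S)$ classifies $\GG_a$-torsors with a relative connection. This applies to $X/B$ and to $Z$.

Let $S$ have characteristic $p$. Let $V^{(p)}$ be the pullback of $V$ along the Frobenius of $S$, with projection $\epsilon:V^{(p)}\to V$. If $V/S$ is smooth, the Cartier operator $\mathsf C$ gives an exact sequence of \'etale sheaves
\[
1\to\cO^\times_{V^{(p)}}\to\cO_V^\times\xrightarrow{d\log}\Omega^{1,\mathrm{cl}}_{V/S}\xrightarrow{\epsilon^*-\mathsf C}\Omega^1_{V^{(p)}/S}\to0 .
\]
The maps $f\mapsto df$ and $\eta\mapsto\epsilon^*\eta$ send the complex $[\cO_V\to\Omega^1_{V/S}]$ to the last two terms. On smooth algebras this gives a natural map from that complex to $R\Gamma(V^{(p)},\GG_m)[1]$. The complex $[\cO\to L]$ is left Kan extended from smooth algebras, so the map extends to all flat algebras. By Zariski descent we get a homomorphism
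\[
\beta:\mathcal H(V/S)\to H^2(V^{(p)},\GG_m),
\]
natural in $V$ and compatible with base change in $S$.

In the smooth case $\beta$ is, up to sign, the class of the gerbe of line bundles with connection of prescribed $p$-curvature. This is the gerbe of splittings of the corresponding reduction of the algebra of differential operators. The same holds on the charts of $\mathfrak Y$, whose rings are filtered colimits of smooth algebras. By naturality, the class of $\cD$ on $Z'\times\Spec k[s]$ is $\pm\beta(su_0)$. Here $u_0\in\mathcal H(Z/k)$ is the restriction to $Z$ of the cocycle $(\bar\eta_i,\bar\xi_{ij})$.

\subsection{Vanishing of the class}

The complex $[\cO_X\to\Omega^1_{X/B}]$ is $\cO_B$-linear. By the theorem on formal functions, $\mathcal H(X/B)$ is a finite $\cO(B)$-module whose completion at $b$ is the corresponding group for $\mathfrak X$. Approximating the class (\ref{cech}) modulo $\mathfrak m$, we find $u\in\mathcal H(X/B)$ restricting to $u_0$. We include $u$ and this equality among the data defined over $R_0$. We also arrange that the geometric generic fiber $\mathsf A$ of each reduction $X_k\to B_k$ is an abelian variety. Now work over $k$, and consider
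\[
\beta(su)\in H^2\big(X^{(p)}\times\Spec k[s],\GG_m\big).
\]

This class is trivial modulo $s$. Suppose we are given a trivialization modulo $s^n$. The obstruction to extending it modulo $s^{n+1}$ is a class $o\in H^2(X^{(p)},\cO)$. By (L1) this is a projective $\cO(B)$-module, so it suffices to show that $o$ vanishes on $\mathsf A^{(p)}$.

The Picard scheme of an abelian variety is smooth. So the map
\[
H^2(\mathsf A^{(p)},\cO)\to H^2\big(\mathsf A^{(p)}\times\Spec k[s]/s^{n+1},\GG_m\big)
\]
induced by $f\mapsto1+s^nf$ is injective. It sends $o$ to $\beta(su)$. The inversion of $\mathsf A$ acts by $-1$ on $H^0(\Omega^1)$ and on $H^1(\cO)$. As $p$ is odd, it acts by $-1$ on $\mathcal H(\mathsf A)$, and hence on $\beta(su)$. But it acts by $+1$ on $H^2(\cO)=\wedge^2H^1(\cO)$. Therefore $2o=0$, and $o=0$.

We obtain compatible trivializations modulo all powers of $s$. Restricting to the fiber over $b$ gives compatible splitting bundles for $\cD$ on $Z'\times\Spec k[s]/s^n$. After a twist by a line bundle on $Z'$, the first of them is $\phi_*\cO_{Z_1}$. By Grothendieck's existence theorem they define a splitting over $k[[s]]$. By Artin approximation there is then a splitting over an \'etale neighborhood $T$ of $0$ with the same restriction to $s=0$. This proves Proposition \ref{model}(ii).

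\begin{thebibliography}{99}
\bibitem{anf} G. Ancona, D. Fratila, Ng\^o support theorem and polarizability of quasi-projective commutative group schemes, \'Epijournal G\'eom. Alg\'ebrique 8 (2024).
\bibitem{ari} D. Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, J. Algebraic Geom. 22 (2013).
\bibitem{af} D. Arinkin, R. Fedorov, Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration, Duke Math. J. 165 (2016).
\bibitem{art} M. Artin, Versal deformations and algebraic stacks, Invent. Math. 27 (1974).
\bibitem{bai} D. Z. Bai, Arinkin's sheaf and Hilbert schemes, arXiv:2611.26699.
\bibitem{bar} D. Baraglia, Topological T-duality for torus bundles with monodromy, Rev. Math. Phys. 27 (2015).
\bibitem{bb} R. Bezrukavnikov, A. Braverman, Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case, Pure Appl. Math. Q. 3 (2007).
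\bibitem{bk1} R. Bezrukavnikov, D. Kaledin, McKay equivalence for symplectic resolutions of quotient singularities, Proc. Steklov Inst. Math. 246 (2004).
\bibitem{bk2} R. Bezrukavnikov, D. Kaledin, Fedosov quantization in positive characteristic, J. Amer. Math. Soc. 21 (2008).
\bibitem{bktv} E. Bogdanova, D. Kubrak, R. Travkin, V. Vologodsky, The canonical twistor quantization of symplectic varieties in characteristic $p$, arXiv:2211.17261.
\bibitem{bv} E. Bogdanova, V. Vologodsky, On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$, Compos. Math. 160 (2024), arXiv:2011.08259.
\bibitem{bi} T. Bridgeland, S. Iyengar, A criterion for regularity of local rings, C. R. Math. Acad. Sci. Paris 342 (2006).
\bibitem{bkr} T. Bridgeland, A. King, M. Reid, The McKay correspondence as an equivalence of derived categories, J. Amer. Math. Soc. 14 (2001).
\bibitem{bm} T. Bridgeland, A. Maciocia, Fourier--Mukai transforms for K3 and elliptic fibrations, J. Algebraic Geom. 11 (2002).
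\bibitem{dr} V. Dolgushev, C. Rogers, A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras, J. Algebra 430 (2015).
\bibitem{dp} R. Donagi, T. Pantev, Torus fibrations, gerbes, and duality, Mem. Amer. Math. Soc. 193 (2008).
\bibitem{gr} O. Gabber, L. Ramero, {\em Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem{gro} M. Groechenig, Moduli of flat connections in positive characteristic, Math. Res. Lett. 23 (2016).
\bibitem{hs} M. Hartlieb, S. Shah, Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components, arXiv:2603.11350.
\bibitem{har} R. Hartshorne, On the de Rham cohomology of algebraic varieties, Publ. Math. IH\'ES 45 (1975).
\bibitem{hin} V. Hinich, Descent of Deligne groupoids, Internat. Math. Res. Notices (1997).
\bibitem{hl} D. Huybrechts, M. Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
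\bibitem{hn} D. Huybrechts, M. Nieper-Wisskirchen, Remarks on derived equivalences of Ricci-flat manifolds, Math. Z. 267 (2011).
\bibitem{kkp} L. Katzarkov, M. Kontsevich, T. Pantev, Hodge theoretic aspects of mirror symmetry, Proc. Sympos. Pure Math. 78 (2008).
\bibitem{kel} B. Keller, On the cyclic homology of ringed spaces and schemes, Doc. Math. 3 (1998).
\bibitem{kim} Y.-J. Kim, The dual Lagrangian fibration of known hyper-K\"ahler manifolds, arXiv:2109.03987.
\bibitem{lan} A. Langer, Moduli spaces of sheaves in mixed characteristic, Duke Math. J. 124 (2004).
\bibitem{lar} A. Larsen, Fourier duality on compactified Prym fibrations, arXiv:2609.31604.
\bibitem{mat} D. Matsushita, Higher direct images of dualizing sheaves of Lagrangian fibrations, Amer. J. Math. 127 (2005).
\bibitem{msy} D. Maulik, J. Shen, Q. Yin, Dualizable abelian fibrations, arXiv:2602.19318.
\bibitem{mou} T. Moulinos, Derived Azumaya algebras and twisted $K$-theory, Adv. Math. 351 (2019).
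\bibitem{muk} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. 81 (1981).
\bibitem{ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).
\bibitem{sac} G. Sacc\`a, Compactifying Lagrangian fibrations, arXiv:2411.06505.
\bibitem{saw} J. Sawon, Twisted Fourier--Mukai transforms for holomorphic symplectic four-folds, Adv. Math. 218 (2008).
\bibitem{sch} C. Schnell, Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds, arXiv:2303.05364.
\bibitem{sim} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, Publ. Math. IH\'ES 79 (1994).
\bibitem{wei} C. Weibel, The Hodge filtration and cyclic homology, $K$-Theory 12 (1997).
\bibitem{yu} H. Yu, Autoduality of compactified Pryms for \'etale double covers of curves with planar singularities, arXiv:2605.29432.
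\end{thebibliography}

\end{document}
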